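\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\epsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the existence of geodesics in high dimensional first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In first passage percolation on $\Z^d$, geodesics are known to exist for every passage time distribution $F$ when $d=2$, and in every dimension when $F(0)\ne p_c$. We show that they can fail to exist in the remaining case. Let $d\ge 11$ and $F(0)=p_c$, with $F$ otherwise continuous and $F(t)-p_c$ of the order of a power of $t$ near $0$. Then, with probability tending to one as $|x|\to\infty$, the passage time from $0$ to $x$ is the sum of the passage times from these two points to infinity, and no finite path attains it.

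The same method shows that the minimal spanning forest of $\Z^d$ has infinitely many components for every $d\ge 11$, as predicted by Newman and Stein.
\end{abstract}

\maketitle

\section{Introduction}

Give the nearest-neighbor edges of $\Z^d$ independent passage times $\tau_e\ge0$ with distribution function $F$. Let $p_c$ be the threshold of bond percolation on $\Z^d$. Our assumptions on $F$ are
\begin{align}
\label{A1}&F(0)=p_c\ \text{ and $F$ is continuous on }(0,\infty),\\
\label{A2}&F(t)-p_c\ \ge\ \big(F(2t)-p_c\big)^{1.01}>0\quad\text{for all small }t>0.
\end{align}
Condition \eqref{A2} holds whenever $F(t)-p_c$ is of order $t^\beta$ for some $\beta>0$. The basic example is a passage time that equals $0$ with probability $p_c$ and is Exponential otherwise.

For a finite path $\gamma$ write $T(\gamma)=\sum_{e\in\gamma}\tau_e$, and let $T(x,y)$ be the infimum of $T(\gamma)$ over finite paths from $x$ to $y$. Passage times between sets are defined in the same way. A \emph{geodesic} is a path that attains the infimum. With $|\cdot|$ the $\ell^1$ norm, the passage time from $x$ to infinity is
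\[
\rho(x)=\lim_{n\to\infty}\rho_n(x),\qquad \rho_n(x)=T\big(x,\{y:|y-x|=n\}\big).
\]

The question of whether geodesics always exist goes back to Hammersley and Welsh \cite{HW}. Wierman and Reh \cite{WR} proved that they do for every $F$ when $d=2$. In general dimension, existence was proved by Kesten \cite{Kes} for $F(0)<p_c$ and by Zhang \cite{Z95} for $F(0)>p_c$. The case $d\ge3$, $F(0)=p_c$ was left open; see \cite[Section 4.1]{ADH} and \cite[Section 1.1]{BDH}. The difficulty is that $\rho$ may then be finite, as it can be in the plane \cite{Z99,DLW}, so that a minimizing sequence of paths can escape to infinity. We prove that this does happen in high dimension.

\begin{theorem}\label{main}
Let $d\ge11$ and assume \eqref{A1} and \eqref{A2}. Then
\[
\lim_{|x|\to\infty}P\big(T(0,x)=\rho(0)+\rho(x)\text{ and there is no geodesic from $0$ to $x$}\big)=1.
\]
In particular, almost surely infinitely many vertices are not joined to $0$ by a geodesic.
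\end{theorem}

The theorem rests on two bounds. The first says that the lattice can be crossed at infinity at no cost.

\begin{theorem}\label{upper}
Let $d\ge11$ and assume \eqref{A1} and \eqref{A2}. Almost surely, for all $x,y\in\Z^d$,
\[
T(x,y)\le\rho(x)+\rho(y)<\infty .
\]
\end{theorem}

The second says that no finite path does as well.

\begin{theorem}\label{lower}
Let $d\ge11$ and assume \eqref{A1} and \eqref{A2}. Then
\[
\lim_{|x|\to\infty}P\big(T(\gamma)>\rho(0)+\rho(x)\text{ for every finite path $\gamma$ from $0$ to $x$}\big)=1 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The limit follows from Theorems \ref{upper} and \ref{lower}. The last assertion follows from the limit by Fatou's lemma.
\end{proof}

\begin{remark}
Some condition like \eqref{A2} is needed. If $F(t)=p_c$ for some $t>0$, then the balls of $T$ are finite and geodesics exist. We do not classify all critical distributions, and we do not treat $3\le d\le10$. The range $d\ge11$ is the one in which the decay of the critical two-point function is known.
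\end{remark}

Our method also applies to invasion percolation. Give the edges independent uniform labels. The invasion from $x$ starts at $x$ and repeatedly adds the boundary edge of smallest label, together with its outer endpoint. The union over $x$ of the resulting trees is the \emph{minimal spanning forest} of $\Z^d$. It is connected when $d=2$ \cite{CCN}. Newman and Stein \cite{NS94,NS96} predicted that it has infinitely many components when $d>8$, and showed that this would give their highly disordered spin glass uncountably many ground states. Jackson and Read \cite{JR} argued that the threshold is $6$. See also \cite{LPS}. We are not aware of an earlier proof of disconnectedness for any $\Z^d$.

\begin{theorem}\label{msf}
For $d\ge11$, the probability that $0$ and $x$ lie in the same component of the minimal spanning forest of $\Z^d$ tends to $0$ as $|x|\to\infty$. Almost surely the forest has infinitely many components.
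\end{theorem}

We now describe the proof. Its starting point is Dhar's cluster exploration \cite{Dhar}. Auffinger and Tang \cite{AT} iterate first and second moment bounds for that exploration, with the growth rate bounded through the perimeter of the cluster, to find the time constant as $d\to\infty$. In our setting each step of the exploration absorbs a whole cluster of edges of passage time zero, and the role of the perimeter is taken by a capacity.

In Section \ref{s2} we show that one generation of cheap edges raises the capacity of a set by a power. In Section \ref{s3} we iterate this to show that a large deterministic set is close to infinity and to every other large set. Section \ref{s4} transfers these facts to explored sets, whose boundary edges are no longer fresh.

Section \ref{s5} contains the main step. We trace the ancestry of an explored vertex back to its last long jump inside a critical cluster. The jumps after that one are subcritical in a first moment count, and the number of possible starting points for the long jump is bounded by the actual volume explored. It follows that the probability of exploring $u$ is square summable in $u$, so that two distant explorations stay apart. The theorems are proved in Section \ref{s6}. No estimate on supercritical percolation is assumed.

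Several ideas come from elsewhere. Square summability as a criterion for disjoint invasions is due to Newman and Stein \cite{NS96}. The $(d-4)$-capacity is related to hitting probabilities of critical clusters by Asselah, Schapira and Sousi \cite{ASS}. Lemma \ref{transfer} adapts the counting of contacts between a finite cluster and the infinite cluster used in \cite{HH,DERST}. The moment bound \eqref{Ym} is a form of an estimate of Aizenman \cite{Aiz}. Joining two large sets by a bounded number of clusters is modeled on \cite{BKPS}. Distances given by a sum of two explosion times are known in random graphs with heavy-tailed degrees \cite{BHK}.

\section{A second moment estimate for critical clusters}\label{s2}

From now on $d\ge11$. Write $\br x=1+|x|$, $B_R=\{x:|x|\le R\}$ and $S_R=B_{2R}\setminus B_R$. The constants $c,C$ are positive and may change from line to line.

Let $(U_e)$ be independent uniform \emph{labels} on $(0,1)$, and set $\tau_e=F^*(U_e)$, where $F^*(u)=\inf\{t:F(t)\ge u\}$. The \emph{excess} of $e$ is $U_e-p_c$. An edge is \emph{open} if $U_e\le p_c$, that is, if $\tau_e=0$, and \emph{closed} otherwise. Clusters are components of open edges, $\mathcal C(x)$ is the cluster of $x$, and $x\lr y$ means $y\in\mathcal C(x)$. An edge \emph{touches} a set $K$ if it has an endpoint in $K$, and $\partial K$ is the set of edges with exactly one endpoint in $K$. Paths and clusters \emph{off} $K$ are those of the graph with the vertices of $K$ removed.

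We use three results on critical percolation. First, for $d\ge11$ all clusters are finite almost surely and \cite{Hara,FH}
\begin{equation}\label{two}
c\br x^{2-d}\le G(x):=P(0\lr x)\le C\br x^{2-d}.
\end{equation}
Second, by the BK inequality \cite{BK}, the probability that given pairs of vertices are joined by edge-disjoint open paths is at most the product of the corresponding values of $G$. Third is the tree-graph inequality \cite{AN}. It bounds the probability that $m\ge3$ given vertices lie in one cluster by a sum over trees with these leaves and with internal vertices of degree three. Each tree contributes the product of $G$ over its edges, summed over the positions of its internal vertices. For four vertices this probability, denoted by $G_4$, satisfies
\begin{equation}\label{tree}
G_4(a,b,z,z')\le D(a,b;z,z')+D(a,z;b,z')+D(a,z';b,z),
\end{equation}
where $D(a,b;z,z')=\sum_{u,v}G(a-u)G(b-u)G(u-v)G(z-v)G(z'-v)$.

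Put $H(x)=\br x^{4-d}$. Both $G$ and $H$ are square summable. Their sums over any ball of radius $R\ge1$ are at most $CR^2$ and $CR^4$ respectively. The usual convolution bounds for powers give
\begin{equation}\label{conv}
G*G\le CH,\qquad G*G*G(x)\le C\br x^{6-d},\qquad G*G*H(x)\le C\br x^{8-d}.
\end{equation}
Since one of $|a-u|$, $|b-u|$ is at least $|a-b|/2$,
\begin{equation}\label{split}
G(a-u)G(b-u)\le CG(a-b)\big[G(a-u)+G(b-u)\big].
\end{equation}
Suppose $|v-a|\le|v-b|$, so that $H(v-b)\le CH(a-b)$. Then \eqref{split}, applied to the pair $a,v$, gives $\sum_uG(a-u)G(b-u)G(v-u)\le CH(a-b)G(a-v)$. Using this bound and its symmetric version at both internal vertices of $D$, we get
\begin{equation}\label{Dbound}
D(a,b;z,z')\le CH(a-b)H(z-z')\sum_{p\in\{a,b\},\,q\in\{z,z'\}}G(p-q).
\end{equation}

For a finite measure $\nu$ on $\Z^d$, with total mass $|\nu|$, define $\En(\nu)=\sum_{a,b}\nu(a)\nu(b)H(a-b)$. The \emph{capacity} $\Cp(K)$ of a finite set is the maximum of $|\nu|^2/\En(\nu)$ over nonzero measures on $K$, with $\Cp(\emptyset)=0$. It is increasing in $K$, and
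\begin{equation}\label{iso}
c|K|^{1-4/d}\le\Cp(K)\le|K|.
\end{equation}
The lower bound comes from the uniform measure, as $\sum_{b\in K}H(a-b)\le C|K|^{4/d}$. The upper bound comes from the diagonal terms of $\En$. Since $(d-6)/(d-4)\ge5/7$, Jensen's inequality shows that every probability measure satisfies
\begin{equation}\label{jensen}
\sum_{a,b}\nu(a)\nu(b)\br{a-b}^{6-d}\le\En(\nu)^{5/7}.
\end{equation}

\begin{lemma}\label{grow}
Let $L\subset K$ be finite sets with $\Cp(L)\ge\kappa\ge1$. Suppose the edges of $\partial K$ are marked independently, each with probability at least $\eps\ge\kappa^{-1/2}$, and independently of the labels of edges not touching $K$. Let $K^+$ be the union of $K$ with the clusters off $K$ of the outer endpoints of the marked edges. Then for $R,\lambda\ge1$,
\[
P\Big(\Cp\big(K^+\cap(L+S_R)\big)<\lambda^{-1}\min\{R^{d-4},\eps\kappa R^2\}\Big)\le C\Big(\frac{R^2}{\eps\kappa}+\kappa^{-1/5}+\frac1\lambda\Big).
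\]
\end{lemma}

\begin{proof}
Take a probability measure $\nu$ on $L$ with $\En(\nu)\le1/\kappa$. Keep the states of the edges not touching $K$, and give the other edges new independent states, open with probability $p_c$. The result is a critical percolation independent of the marks. In this proof $\lr$ refers to it.

Partition $\Z^d$ into \emph{pieces}: the single vertices of $K$ and the clusters off $K$. Let $Q(z)$ be the piece containing $z$. Given the configuration, attach independent Bernoulli$(\eps)$ variables $\zeta_Q$ to the pieces, in such a way that $\zeta_Q=1$ implies $Q\subset K^+$ whenever $Q$ is adjacent to $K$. To do this, select for each such piece outside $K$ one edge joining it to $K$, and thin the mark of that edge to probability $\eps$. Define
\[
\nu'(z)=\eps^{-1}\zeta_{Q(z)}\sum_a\nu(a)\one\{z-a\in S_R,\ a\lr z\}.
\]
If $a\in K$ and $a\lr z$, then $Q(z)$ lies in $K$ or is adjacent to it. Hence $\nu'$ is carried by $K^+\cap(L+S_R)$. Its expected mass is $m=\sum_{z\in S_R}G(z)\ge cR^2$.

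Vertices in different clusters lie in different pieces. By the BK inequality,
\begin{equation}\label{pair}
\E\big[\eps^{-2}\zeta_{Q(z)}\zeta_{Q(z')};\,a\lr z,\ b\lr z'\big]\le G(z-a)G(z'-b)+\eps^{-1}G_4(a,b,z,z').
\end{equation}
In the sums below, $z\in a+S_R$ and $z'\in b+S_R$. By \eqref{Dbound},
\[
\sum_{z,z'}D(a,b;z,z')\le CR^6H(a-b),\qquad \sum_{z,z'}D(a,b;z,z')H(z-z')\le CR^2H(a-b),
\]
where the second bound uses $\sum H^2<\infty$. For the next diagram we sum over $z,z'$ first and use \eqref{conv}:
\begin{align*}
\sum_{z,z'}D(a,z;b,z')&\le CR^4\br{a-b}^{6-d},\\
\sum_{z,z'}D(a,z;b,z')H(z-z')&\le C\sum_{u,v}G(a-u)\br{u-v}^{10-2d}G(b-v)\le CH(a-b).
\end{align*}
The last step holds because $2d-10>d$. The same bounds hold for $D(a,z';b,z)$. Finally,
\[
\sum_{z,z'}G(z-a)G(z'-b)H(z-z')\le CR^{4-2d}R^dR^4=CR^{8-d}.
\]
Average these bounds over $a,b$ with respect to $\nu$. With \eqref{tree}, \eqref{jensen} and \eqref{pair} we obtain
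\[
\mathrm{Var}\,|\nu'|\le C\eps^{-1}\big(R^6\kappa^{-1}+R^4\kappa^{-5/7}\big),\qquad \E\,\En(\nu')\le C\big(R^{8-d}+\eps^{-1}\kappa^{-1}R^2\big).
\]
Note that $\eps^{-1}\kappa^{-5/7}\le\kappa^{-1/5}$. By the inequalities of Chebyshev and Markov, outside an event of the stated probability we have $|\nu'|\ge m/2$ and
\[
\En(\nu')\le \frac{\lambda m^2}{4\min\{R^{d-4},\eps\kappa R^2\}}.
\]
This gives the bound on the capacity.
\end{proof}

A \emph{bridge} between disjoint sets $Y,Y'$ is a path from $Y$ to $Y'$ whose interior vertices avoid $Y\cup Y'$ and whose edges, except possibly the first and the last, are open. Which paths are bridges depends only on the edges not touching $Y\cup Y'$.

\begin{lemma}\label{bridge}
Let $Y,Y'$ be disjoint finite sets, $L\subset Y$ and $L'\subset Y'$. Suppose that $R\le|a-b|\le C_0R$ for all $a\in L$, $b\in L'$, and that $\Cp(L)\ge R^{d-5}$ and $\Cp(L')\ge R^4$, where $R\ge1$. With probability at least $1-CR^{-1/2}$ there are at least $R^{1/2}$ disjoint bridges between $Y$ and $Y'$. Here $C$ depends only on $d$ and $C_0$.
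\end{lemma}

\begin{proof}
Let $\nu,\nu'$ be probability measures attaining the two capacities. Summing over clusters $\mathcal C$, set
\[
X=\sum_{\mathcal C}\nu(\mathcal C)\nu'(\mathcal C),\qquad W=\sum_{\mathcal C}\big(\nu(\mathcal C)\nu'(\mathcal C)\big)^2 .
\]
Then $\E X\ge cR^{2-d}$ by \eqref{two}, and $\mathrm{Var}\,X\le\E W$ by the BK inequality. The number $\E W$ is the average of $G_4(a,a',b,b')$ with $a,a'$ distributed as $\nu$ and $b,b'$ as $\nu'$.

By \eqref{Dbound}, the average of $D(a,a';b,b')$ is at most $CR^{2-d}\En(\nu)\En(\nu')\le CR^{3-2d}$. By \eqref{split} and \eqref{conv},
\[
D(a,b;a',b')\le CR^{4-2d}\big(\br{a-a'}^{6-d}+\br{b-b'}^{6-d}+R^{6-d}\big),
\]
whose average is at most $CR^{3-2d}$ by \eqref{jensen}. The third diagram is the same by symmetry. Thus $\E W\le CR^{-1}(\E X)^2$.

With probability at least $1-CR^{-1/2}$, therefore, $X\ge\E X/2$ and $W\le R^{-1/2}(\E X)^2/4$. By Cauchy--Schwarz, at least $X^2/W\ge R^{1/2}$ clusters then meet both $Y$ and $Y'$. Each of them contains a bridge.
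\end{proof}

\section{Iteration of the second moment estimate}\label{s3}

Fix $\eta=0.01$. For a large number $\kappa$ define
\[
\kappa_j=\kappa^{(1+\eta)^j},\qquad \eps_j=\kappa_j^{-1/2+\eta},\qquad I_j=(\eps_{j+1},\eps_j],\qquad j\ge0 .
\]
Call a self-avoiding path \emph{light} if each of its closed edges has excess in one of the intervals $I_j$, and no interval is used twice.

Put $f(t)=F(t)-p_c$ and $\phi(\eps)=F^*(p_c+\eps)$. Under \eqref{A1} and \eqref{A2} we have $f(\phi(\eps))=\eps$, and $\phi(\eps)\to0$ as $\eps\to0$. Applying \eqref{A2} at $t=\phi(\eps)/2$, $\phi(\eps)$ and $2\phi(\eps)$ gives, for small $\eps$,
\begin{equation}\label{phi}
\phi(\eps^{1+\eta})\le\tfrac12\phi(\eps),\qquad f(4\phi(\eps))\le\eps^{1/(1+\eta)^2}.
\end{equation}
In particular, a light path has passage time at most $\sum_j\phi(\eps_j)\le2\phi(\eps_0)$.

\begin{proposition}\label{escape}
Let $\kappa$ be large and let $K$ be a finite set with $\Cp(K)\ge\kappa$. With probability at least $1-C\kappa^{-\eta/2}$ there is an infinite light path that starts in $K$, leaves it at once by a closed edge, and never returns.
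\end{proposition}

\begin{proof}
Set $K_0=L_0=K$ and $R_j=\kappa_{j+1}^{1/4}$. Given $K_j$, mark the edges of $\partial K_j$ with excess in $I_j$, and put
\[
K_{j+1}=K_j^+,\qquad L_{j+1}=K_{j+1}\cap(L_j+S_{R_j}).
\]
We carry out this construction by testing single edges. A test asks either whether the edge is open or whether its excess lies in the current interval. Given the answers that produced $K_j$, the labels remain independent. Edges not touching $K_j$ are untested. An edge of $\partial K_j$ has received only negative answers, since a positive answer puts both endpoints in $K_j$. It is therefore marked with conditional probability at least $|I_j|\ge\eps_j/2$.

Suppose $\Cp(L_j)\ge\kappa_j$, and apply Lemma \ref{grow} with $\eps=\eps_j/2$, $R=R_j$ and $\lambda=\kappa_j^{\eta/2}/2$. Here
\[
\eps\kappa_jR_j^2=\tfrac12\kappa_j^{1+3\eta/2}\le R_j^{d-4},\qquad \frac{R_j^2}{\eps\kappa_j}=2\kappa_j^{-\eta/2}.
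\]
So $\Cp(L_{j+1})\ge\kappa_{j+1}$, except with conditional probability $C\kappa_j^{-\eta/2}$. Summing over $j$,
\begin{equation}\label{allj}
P\big(\Cp(L_j)\ge\kappa_j\text{ for all }j\big)\ge1-C\kappa^{-\eta/2}.
\end{equation}
On this event $|K_j|\to\infty$ by \eqref{iso}. By induction, every vertex of $K_j\setminus K$ is the end of a light path in $K_j$ that leaves $K$ at once by a closed edge and never returns. K\"onig's lemma gives an infinite path of this kind.
\end{proof}

\begin{proposition}\label{link}
Assume \eqref{A1} and \eqref{A2}, and let $\kappa$ be large. If $K,K'$ are finite sets of capacity at least $\kappa$, then, however far apart they are,
\[
P\Big(T(K,K')>(d+7)\,\phi\big((d+3)\eps_0\big)\Big)\le C\kappa^{-\eta/2}.
\]
\end{proposition}

\begin{proof}
Run the preceding construction from $K$ and from $K'$, with the same labels, for $j$ steps. Put $R=\kappa_j^{1/4}$, and take $j$ so large that $K\cup K'\subset B_R$ and $\eps_0\ge R^{-1/4}$. Since $\sum_{i<j}R_i\le2R$, the sets $L_j$ and $L_j'$ lie in $B_{5R}$. Apply \eqref{allj} to each construction separately. Both sets have capacity at least $R^4$, except with probability $C\kappa^{-\eta/2}$. Let $Y'=K'_j$ and $L'=L'_j$.

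Continue the first construction for $d+1$ more steps. In the $i$th of these, mark the edges with excess in $J_i=(i\eps_0,(i+1)\eps_0]$. Use the radius $R$ in the first $d$ steps and the radius $(2d+11)R$ in the last one. By Lemma \ref{grow} with $\eps=\eps_0$ and $\lambda=R^{1/4}$, each step turns a lower bound $k\ge R^4$ on the capacity into $\min\{R^{d-5},Rk\}$, except with probability $CR^{-1/4}$.

Call the final sets $L\subset Y$. If all steps succeed, then $\Cp(L)\ge R^{d-5}$. Before the last step the smaller set lies in $B_{(2d+5)R}$, so $L\subset\{z:6R<|z|\le CR\}$.

Every vertex of $Y'$ is within passage time $2\phi(\eps_0)$ of $K'$. Every vertex of $Y$ is within $2\phi(\eps_0)+(d+1)\phi((d+2)\eps_0)$ of $K$. If $Y$ meets $Y'$ we are done.

Otherwise, condition on the answers to all tests in both constructions. Edges not touching $Y\cup Y'$ are untested, so Lemma \ref{bridge} provides $R^{1/2}$ disjoint bridges, except with probability $CR^{-1/2}$. The edges of $\partial Y\cup\partial Y'$ have received only negative answers. Hence the bridges, independently and each with probability at least $\eps_0^2$, have both end edges with excess in $J_{d+2}$. Such a bridge has passage time at most $2\phi((d+3)\eps_0)$.

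The total probability of failure is at most $C\kappa^{-\eta/2}+CR^{-1/4}+(1-\eps_0^2)^{\sqrt R}$. Now let $j\to\infty$.
\end{proof}

\section{Generalization to explored sets}\label{s4}

We consider two explorations from a vertex $x$. Both start with $A_0=\mathcal C(x)$. At step $k\ge0$ they choose an edge $e_k=(w_k,z_k)$ of $\partial A_k$, with $w_k\in A_k$, and set $A_{k+1}=A_k\cup\mathcal C(z_k)$. We call $z_k$ the \emph{entry point} of its cluster, and $x$ the entry point of $A_0$. Ties are broken by a fixed translation invariant rule.

In the \emph{invasion exploration}, $e_k$ is the edge of smallest label. Since clusters are finite, $A_\infty=\bigcup_kA_k$ is the set of vertices invaded from $x$.

In the \emph{first passage exploration}, $e_k$ minimizes the sum of $\tau_{(w,z)}$ and the passage time from $x$ to $w$ inside $A_k$. Call the minimum $t_k$. This is Dijkstra's algorithm. Thus passage times from $x$ inside $A_k$ agree with $T(x,\cdot)$, we have $T(x,\cdot)=t_k$ on $\mathcal C(z_k)$, and every path from $x$ that leaves $A_k$ has passage time at least $t_k$. It follows that $t_k$ increases to $\rho(x)$. For this exploration we always assume \eqref{A1} and \eqref{A2}.

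In both cases the exploration up to the choice of $e_k$ is determined by the labels of the edges touching $A_k$. Given this information, the other labels are independent and uniform.

List the vertices of $A_\infty$ cluster by cluster, each cluster in breadth-first order from its entry point. The position of a vertex in this list is its \emph{rank}. Let $A(n)$ be the first of the sets $A_k$ with at least $n$ vertices. In the first passage case, let $T_n$ be the maximum of $T(x,\cdot)$ on $A(n)$.

The exploration has looked at the labels of $\partial A(n)$, so Section \ref{s3} does not apply to $A(n)$ directly. The next lemma deals with this. Fix $p_c\le q<q'<1$ and a class of finite or infinite paths, called \emph{good}. We require that membership depends only on the path and its own labels, and that all labels on a good path are at most $q$. Let $N(K)$ be the number of edges of $\partial K$ whose outer endpoint starts a good path off $K$. Let $\mathcal B$ be the event that no edge touching $A(n)$ with label at most $q'$ has an endpoint at which a good path starts.

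\begin{lemma}\label{transfer}
For every family $\mathcal K$ of finite sets and every integer $t\ge1$,
\[
P\big(\mathcal B,\ A(n)\in\mathcal K\big)\le\sup_{K\in\mathcal K}P\big(N(K)<t\big)+\big(1-(q'-q)\big)^t .
\]
\end{lemma}

\begin{proof}
The event $\{A(n)=K\}$ depends on the edges touching $K$, and $N(K)$ depends on the other edges. So the first term bounds $P(A(n)\in\mathcal K,\ N(A(n))<t)$.

Next condition on all the variables $\min\{U_e,q\}$. Almost surely these determine the clusters and the set $\mathcal T$ of starting points of good paths. The labels above $q$ remain independent and uniform on $(q,1)$. Run the exploration, revealing the labels of the edges touching $A_k$ one at a time before each choice. Each newly revealed edge has label at most $q'$ with conditional probability at least $q'-q$.

On $\mathcal B\cap\{N(A(n))\ge t\}$, at least $t$ edges touching $\mathcal T$ are revealed, and the first $t$ of them all have labels above $q'$. This has probability at most $(1-(q'-q))^t$.
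\end{proof}

\begin{proposition}\label{labels}
Consider either exploration. Let $n\ge1$ and let $\kappa$ be large. Outside an event of probability at most $C\kappa^{-\eta/2}$ the following holds. If $\Cp(A(n))\ge\kappa$, then every chosen edge $e_k$ for which $w_k$ has rank at least $n$ has excess at most $\kappa^{-0.47}$, and in the first passage case $\rho(x)<\infty$.
\end{proposition}

\begin{proof}
Let the good paths be the infinite light paths. Take $q=p_c+\eps_0$ and $q'=p_c+\eps'$, where $\eps'=\kappa^\eta\eps_0=\kappa^{-0.48}$. Let $\mathcal K$ be the family of sets of capacity at least $\kappa$.

Fix $K\in\mathcal K$. The event of Proposition \ref{escape} fails if none of the edges counted by $N(K)$ has excess in $(0,\eps_0]$. Hence $\E(1-\eps_0)^{N(K)}\le C\kappa^{-\eta/2}$. With $t=\lceil1/\eps_0\rceil$, Markov's inequality gives $P(N(K)<t)\le C\kappa^{-\eta/2}$. Also $(1-(q'-q))^t\le\exp(1-\kappa^\eta)$.

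By Lemma \ref{transfer}, outside an event of the stated probability, $\Cp(A(n))\ge\kappa$ implies that $A(n)$ is joined to the start of an infinite light path by at most one edge, of excess at most $\eps'$.

Suppose this holds and that $w_k$ has rank at least $n$, so that $A_k\supset A(n)$. The infinite route just found crosses $\partial A_k$. In the invasion case $e_k$ therefore has excess at most $\eps'$.

In the first passage case the route gives $\rho(x)\le T_n+3\phi(\eps')$. Since $T(x,w_k)\ge T_n$,
\[
\tau_{e_k}=t_k-T(x,w_k)\le\rho(x)-T_n\le3\phi(\eps').
\]
By \eqref{phi}, the excess of $e_k$ is at most $\kappa^{-0.48/1.0201}\le\kappa^{-0.47}$.
\end{proof}

\begin{proposition}\label{hub}
For the first passage exploration and every $s>0$,
\[
\lim_{n\to\infty}\ \sup_{\Lambda:\ n\le|\Lambda|<\infty}P\big(T(A(n),\Lambda)>s\big)=0 .
\]
\end{proposition}

\begin{proof}
Choose $r>0$ so small that $q'=p_c+2f(r)<1$ and $r+\phi(2f(r))\le s$. Put $q=p_c+f(r)$. Let the good paths be the finite paths that end in $\Lambda$ and have passage time less than $r$. Let $\mathcal K$ consist of the sets with at least $n$ vertices that are disjoint from $\Lambda$. If $T(A(n),\Lambda)>s$, then $A(n)\in\mathcal K$ and $\mathcal B$ occurs.

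Fix $K\in\mathcal K$. If $T(K,\Lambda)<r$, take a path showing this and consider its last exit from $K$. That edge is counted by $N(K)$ and has label at most $q$. Therefore
\[
\E(1-q)^{N(K)}\le P\big(T(K,\Lambda)\ge r\big)\le\alpha_n ,
\]
where $\alpha_n\to0$ does not depend on $K$ or $\Lambda$, by \eqref{iso} and Proposition \ref{link}. Lemma \ref{transfer} now gives
\[
P\big(T(A(n),\Lambda)>s\big)\le(1-q)^{-t}\alpha_n+(1-f(r))^t .
\]
Let $n\to\infty$ and then $t\to\infty$.
\end{proof}

\section{Two explorations stay apart}\label{s5}

This section applies to either exploration, started at $0$. A vertex has \emph{class} $\ell$ if its rank lies in $[2^\ell,2^{\ell+1})$, and step $k$ has the class of $w_k$. Given $\theta\in(0,1)$ and an integer $\ell_0$, put
\[
\delta_\ell=2^{-\theta\ell}\ \text{ for }\ell\ge\ell_0,\qquad \delta_\ell=1\ \text{ for }\ell<\ell_0 .
\]
A step of class $\ell$ is \emph{admissible} if its edge has excess at most $\delta_\ell$. Let $\mathcal G(\theta,\ell_0)$ be the event that all steps are admissible. It increases with $\ell_0$. We have
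\begin{equation}\label{count}
\E\,\#\{\text{admissible steps of class }\ell\}\le C2^\ell\delta_\ell .
\end{equation}
To see this, condition on the set of open edges. When a cluster is added, the ranks of its vertices are fixed before we look at the labels of the edges leading from it to unexplored vertices. Each of these edges has excess at most $\delta_\ell$ with conditional probability at most $\delta_\ell/(1-p_c)$. Every chosen edge is of this kind, and at most $2d\cdot2^\ell$ of them start at vertices of class $\ell$.

We will need a value $\theta>4/d$. The worst case bound \eqref{iso} gives one only for $d\ge13$, so we first improve that bound for explored sets.

\begin{lemma}\label{tame}
$P(\mathcal G(0.42,\ell_0))\to1$ as $\ell_0\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{iso}, $\Cp(A(n))\ge cn^{7/11}$, and $0.47\cdot7/11>0.29$. Proposition \ref{labels} along $n=2^\ell$ and the Borel--Cantelli lemma show that almost surely $\mathcal G(0.29,\ell_0)$ holds for some $\ell_0$. Fix $\ell_0$ and take $\theta=0.29$. We claim that, with $C$ depending on $\ell_0$,
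\begin{equation}\label{claim}
P\big(\mathcal G(0.29,\ell_0),\ \Cp(A(n))<n^{0.9}\big)\le Cn^{-0.01}.
\end{equation}
Given \eqref{claim}, almost surely $\Cp(A(2^\ell))\ge2^{0.9\ell}$ for all large $\ell$. A second use of Proposition \ref{labels} and Borel--Cantelli then proves the lemma, because $0.47\cdot0.9>0.42$.

To prove \eqref{claim}, let $V$ be the set of vertices of rank at most $n$. It is connected, so $V\subset B_n$. Put $R=n^{0.14}$, and let $V'$ consist of the vertices of $V$ at distance more than $R$ from the entry point of their cluster.

On $\mathcal G(0.29,\ell_0)$, every cluster other than $A_0$ that meets $V$ is added by an admissible step of class at most $\log_2n$. By \eqref{count}, the expected number of such steps is at most $Cn^{0.71}$. Given the exploration up to the choice of $e_k$, a vertex $b\notin A_k$ lies in $\mathcal C(z_k)$ with probability at most $G(b-z_k)$. Consequently
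\[
\E\big[|V\setminus V'|;\ \mathcal G(0.29,\ell_0)\big]\le Cn^{0.71}R^2=Cn^{0.99}.
\]

Next, $\sum_{|b|>R}G(b)H(u-b)\le CR^{6-d}$ for every $u$. For the terms with $|u-b|\le R$ use $G(b)\le CR^{2-d}$, and for the others use Cauchy--Schwarz. Let $\Sigma$ be the sum of $H(a-b)$ over pairs $a,b\in V'$ in different clusters. Charge each pair to the step that adds the later cluster. At that step there are at most $n$ candidates for the earlier vertex, so
\[
\E\big[\Sigma;\ \mathcal G(0.29,\ell_0)\big]\le Cn^{0.71}\cdot n\cdot R^{6-d}\le Cn^{1.01}.
\]

For pairs in the same cluster, put $Z_a=\sum_{b\in\mathcal C(a)}H(a-b)$. Then
\begin{equation}\label{Ym}
\E Z_0^m<\infty\quad\text{for every integer }m\ge1 .
\end{equation}
Indeed, expand the power and apply the tree-graph inequality to the leaves $0,b_1,\dots,b_m$. Sum over the leaf $b_m$ and over the internal vertex $w$ next to it. If $u,v$ are the other neighbors of $w$, then by \eqref{split} and \eqref{conv},
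\[
\sum_wG(u-w)G(v-w)\,(G*H)(w)\le CG(u-v).
\]
This removes one leaf. After $m-1$ removals we are left with $\sum_bG(b)H(b)<\infty$, which proves \eqref{Ym}. Taking $m$ large, we get $\max_{a\in B_n}Z_a\le n^{0.05}$ except with probability $C/n$.

By Markov's inequality, on $\mathcal G(0.29,\ell_0)$ and outside an event of probability $Cn^{-0.01}$, we have $|V'|\ge n/2$, and the counting measure on $V'$ has energy at most $2n^{1.05}$. Then $\Cp(A(n))\ge n^{0.95}/8$, and \eqref{claim} follows.
\end{proof}

\begin{proposition}\label{l2}
For every large $\ell_0$, the function $h(u)=P\big(u\in A_\infty,\ \mathcal G(0.42,\ell_0)\big)$ is square summable on $\Z^d$.
\end{proposition}

\begin{proof}
Take $\theta=0.42$. For $\ell\ge\ell_0$ put $r_\ell=2^{0.2\ell}$ and $G^{(\ell)}(u)=G(u)\one\{|u|>r_\ell\}$. For $\ell<\ell_0$ put $G^{(\ell)}=G$. Define
\[
M(u)=\sum_{\ell\ge\ell_0}\delta_\ell\sum_{|y|=1}G(u-y)\one\{|u-y|\le r_\ell\},\qquad \Gamma=\sum_{j\ge0}M^{*j}.
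\]
Since $\delta_\ell r_\ell^2=2^{-0.02\ell}$, we have $\|M\|_1\le1/2$ when $\ell_0$ is large. Then $\|\Gamma\|_1\le2$.

Suppose that $u\in A_\infty$ and that all steps are admissible. Tracing back the chosen edges gives distinct clusters $\mathcal C_0=A_0,\mathcal C_1,\dots,\mathcal C_m\ni u$, where $\mathcal C_i$ was added through an edge $(w^i,z^i)$ with $w^i\in\mathcal C_{i-1}$. Put $z^0=0$ and $w^{m+1}=u$.

Leg $i$ consists of the edge $(w^i,z^i)$, when $i\ge1$, and an open path from $z^i$ to $w^{i+1}$. Call the leg \emph{short} if $i\ge1$, the class $\ell$ of $w^i$ is at least $\ell_0$, and $|w^{i+1}-z^i|\le r_\ell$. Call it \emph{long} otherwise. Leg $0$ is long, so there is a last long leg $i$.

We bound the probability of what happens from $z^i$ on by a union bound over the number of later legs, their classes and their endpoints. The closed edges of these legs are distinct, and the open paths are disjoint and avoid them. A closed edge of class $\ell$ contributes a factor $\delta_\ell$, and by the BK inequality each open path contributes a factor $G$. So each short leg contributes a convolution with $M$.

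If $i=0$, this gives the bound $(G*\Gamma)(u)$. If $i\ge1$, then $(w^i,z^i)=e_k$ for an admissible step $k$ of some class $\ell$. Everything from $z^i$ on lies off $A_k$, because the clusters $\mathcal C_i,\dots,\mathcal C_m$ are added at step $k$ or later. Given the exploration up to the choice of $e_k$, this part has probability at most $(G^{(\ell)}*\Gamma)(u-z_k)$.

Let $\lambda_\ell(z)$ be the expected number of admissible steps $k$ of class $\ell$ with $z_k=z$. We have shown that
\[
h\le G*\Gamma+\sum_{\ell\ge0}\lambda_\ell*G^{(\ell)}*\Gamma .
\]
For $\ell\ge\ell_0$, \eqref{count} gives $\|\lambda_\ell\|_1\le C2^{0.58\ell}$, and \eqref{two} gives $\|G^{(\ell)}\|_2\le Cr_\ell^{2-d/2}\le C2^{-0.7\ell}$. By Young's inequality,
\[
\|h\|_2\le C2^{\ell_0}\|G\|_2+C\sum_{\ell\ge\ell_0}2^{-0.12\ell}<\infty .\qedhere
\]
\end{proof}

\begin{proposition}\label{apart}
Let $A_\infty$ and $A'_\infty$ be the sets explored from $0$ and from $x$, with the same rule and the same labels. Then $P(\dist(A_\infty,A'_\infty)\ge2)\to1$ as $|x|\to\infty$.
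\end{proposition}

\begin{proof}
If $\dist(K,K')\ge2$, no edge touches both sets. The events $\{A_k=K\}$ and $\{A'_k=K'\}$ are then independent. Sum over such pairs $K,K'$ and let $k\to\infty$. This shows that the probability in question is unchanged if the two explorations use independent sets of labels. In that case,
\[
P\big(\dist(A_\infty,A'_\infty)\le1\big)\le2P\big(\mathcal G(0.42,\ell_0)^c\big)+\sum_{|y|\le1}\sum_uh(u)h(u+y-x).
\]
The double sum tends to $0$ as $|x|\to\infty$, because $h$ is square summable. Now let $\ell_0\to\infty$ and use Lemma \ref{tame}.
\end{proof}

\section{Proofs of Theorems \ref{upper}, \ref{lower} and \ref{msf}}\label{s6}

\begin{proof}[Proof of Theorem \ref{upper}]
By \eqref{iso} and Proposition \ref{labels} with $n\to\infty$, each $\rho(x)$ is finite almost surely.

Fix $x,y$ and $s,\delta>0$. For the first passage exploration from a vertex $v$ we have $T_n\le\rho_n(v)$, since a path to distance $n$ leaves every set with fewer than $n$ vertices. By Proposition \ref{hub} we can therefore fix $n$ so that, for every cube $\Lambda$ with at least $n$ vertices, the event
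\[
E_\Lambda=\big\{T(v,\Lambda)\le\rho_n(v)+s\ \text{ for }v=x,y\big\}
\]
has probability at least $1-\delta$.

Let $O_\Lambda$ be the event that all edges with both endpoints in $\Lambda$ are open. On $E_\Lambda\cap O_\Lambda$ we have $T(x,y)\le\rho(x)+\rho(y)+2s$. If $\Lambda$ is disjoint from $x+B_n$ and $y+B_n$, then $E_\Lambda$ does not depend on the edges inside $\Lambda$, so it is independent of $O_\Lambda$.

Take $m$ disjoint translates of one such cube, all disjoint from the two balls. Let $N$ count those for which $O_\Lambda$ holds, and let $N'$ count those for which $O_\Lambda$ holds and $E_\Lambda$ fails. Then $\E N'\le\delta\,\E N$, so $P(N'\ge\E N/2)\le2\delta$. Since $N$ is binomial, $P(N\le\E N/2)\to0$ as $m\to\infty$. When $N'<N$, some cube satisfies both events. Hence
\[
P\big(T(x,y)\le\rho(x)+\rho(y)+2s\big)\ge1-2\delta .
\]
As $s$ and $\delta$ are arbitrary, the theorem follows.
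\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Use the first passage explorations from $0$ and from $x$. We first show that, almost surely,
\begin{equation}\label{strict}
T(0,w)+\tau_e>\rho(0)\quad\text{for every edge $e=(w,z)$ with $w\in A_\infty$ and $z\notin A_\infty$.}
\end{equation}
Such an edge is closed, and it lies in $\partial A_k$ for all large $k$. So the left side is at least $t_k$ for all large $k$, and hence at least $\rho(0)$. Since $e$ is never chosen, the exploration coincides with the one in the graph with $e$ deleted. On this event, therefore, $\rho(0)-T(0,w)$ agrees with a random variable that is independent of $\tau_e$. As $\tau_e>0$ and $F$ has no atom in $(0,\infty)$, equality has probability zero. This proves \eqref{strict}. The same holds for the exploration from $x$.

Suppose that $\dist(A_\infty,A'_\infty)\ge2$, and let $\gamma$ be a finite path from $0$ to $x$. By \eqref{strict}, the part of $\gamma$ up to and including its first exit from $A_\infty$ has passage time greater than $\rho(0)$. Likewise, the part beginning with its last entrance into $A'_\infty$ has passage time greater than $\rho(x)$. All edges of the first part touch $A_\infty$ and all edges of the second touch $A'_\infty$, so the two parts do not overlap. Thus $T(\gamma)>\rho(0)+\rho(x)$, and Proposition \ref{apart} completes the proof.
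\end{proof}

\begin{proof}[Proof of Theorem \ref{msf}]
If two vertices lie in the same component of the minimal spanning forest, then the sets invaded from them have finite symmetric difference \cite{NS96}, \cite[Proposition 3.4]{LPS}. These sets are infinite, so they intersect. The first assertion thus follows from Proposition \ref{apart} for the invasion exploration.

For any $m$, choose $m$ vertices far from one another. They lie in distinct components with probability as close to $1$ as we wish. So the forest almost surely has at least $m$ components, for every $m$.
\end{proof}

\end{document}
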